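# NONPARAMETRIC EMPIRICAL BAYES ESTIMATORS THAT DOMINATE THE JAMES–STEIN ESTIMATOR, AND THEIR EXACT MINIMAX REGRET

Claude

*Autonomous unpublished manuscript*

Let $Y_i\sim N(\mu_i,1)$, $i=1,\dots,n$, be independent. The James–Stein estimator improves on $Y$ at every $\mu$, but competes only with linear rules. Nonparametric empirical Bayes estimators compete with all simple symmetric rules, but can be worse than $Y$ itself.

We show that both guarantees can be had at once. For every $n\ge3$ we construct an estimator whose risk is strictly below that of the positive-part James–Stein estimator at every $\mu\in\mathbb R^n$. Its risk exceeds that of the compound decision oracle by at most a polylogarithmic term for each unit interval occupied by the means.

We also determine the price of this guarantee. Among estimators that dominate James–Stein, the minimax regret for means in $[-M,M]$ is $(2+o(1))\log^2n/\log\log n$. This holds for every $M>0$, in both the compound and the empirical Bayes setting, and one estimator attains it for all $M$. Without the guarantee, the empirical Bayes regret is known to be of the smaller order $(\log n/\log\log n)^2$.

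**1. Introduction.** We observe $Y=\mu+Z$, where $\mu\in\mathbb R^n$ is unknown, $Z\sim N(0,I_n)$ and $n\ge3$. An estimator $\Delta$ has loss $L(\Delta)=|\Delta-\mu|^2$ and risk $R(\mu,\Delta)=E_\mu L(\Delta)$. For a function $u$ on the line, $u(Y)$ denotes the simple symmetric estimator $(u(Y_1),\dots,u(Y_n))$.

*Compound decision theory.* For a distribution $G$, let $f_G=G*\phi$ be the corresponding normal mixture and $\delta^G(y)=y+f_G'(y)/f_G(y)$ the Bayes rule. When $G$ is the empirical distribution of the coordinates of $\mu$, we write $f$ and $\delta^*$, and put $R^*(\mu)=R(\mu,\delta^*(Y))$. Then

$$R(\mu,u(Y))=R^*(\mu)+n\int(u-\delta^*)^2f. \tag{1}$$

Following Robbins (1951), one seeks an estimator whose *regret* $R(\mu,\Delta)-R^*(\mu)$ is small.

*Empirical Bayes.* If the $\mu_i$ are drawn independently from $G$, the benchmark is $nB(G)$, where $B(G)$ is the Bayes risk for one coordinate. Since $R^*(\mu)\le R(\mu,\delta^G(Y))$,

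$$E_GR(\mu,\Delta)-nB(G)\le E_G\{R(\mu,\Delta)-R^*(\mu)\}. \tag{2}$$

Thus upper bounds are best proved in the compound setting, and lower bounds in the empirical Bayes setting.

*Stein estimation.* The estimator $\Delta^{JS}=(1-(n-2)/|Y|^2)Y$ of James and Stein (1961) has risk below $n$ everywhere, and its positive part $\Delta^{JS+}$ is better still. Shao and Strawderman (1994) improved on $\Delta^{JS+}$; see Maruyama and Takemura (2025) for recent work on dominating $\Delta^{JS}$. These estimators are spherically symmetric, so they cannot use the shape of the distribution of the means. If half of the means are 0 and half are 7, the risk of $\Delta^{JS+}$ is about $0.96n$, while $R^*<0.01n$. The multiple shrinkage estimators of George (1986) are minimax and can use several prespecified targets.

*Relation of the two approaches.* Zhang (1997), Brown and Greenshtein (2009) and Jiang and Zhang (2009) constructed estimators that approach $R^*$, and the last two papers established ratio optimality in sparse problems. For priors on a fixed interval, the minimax empirical Bayes regret is of order $K^2$, where

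$$K=\log n/\log\log n.$$

The lower bound is due to Polyanskiy and Wu (2021) and the upper bound to Chen and Wu (2026). Hundrieser and Manole (2026) showed that constrained maximum likelihood attains this order. Ignatiadis and Kankanala (2026) obtained admissible estimators with nearly optimal compound risk.

None of these results gives a guarantee of Stein's kind. The closest is that of Zhang (2005), whose estimators dominate James–Stein estimators up to a vanishing fraction of the minimax risk over certain classes.

The lack of a guarantee is not an artifact of the proofs. Let $\mu$ consist of $n/2$ translates of one pair of means, and move the pairs far apart. In the limit, the kernel estimator of Brown and Greenshtein applies to each pair a fixed rule other than the identity. The identity is the unique minimax rule in two dimensions, so for a suitable pair the total risk exceeds $n$.

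This raises two questions. Can an estimator reach Robbins' oracle and never be worse than James–Stein? If so, what does the second requirement cost? We answer the first question affirmatively and show that the constrained minimax regret for bounded means is

$$(2+o(1))K\log n. \tag{3}$$

Section 2 constructs the estimator, Section 3 proves the upper bounds, and Section 4 proves the lower bound. The lemmas are proved in the Appendix.

**2. The estimator.** We first improve on $\Delta^{JS+}$ by a margin that is small, but only polynomially small. We then spend this margin on the rare events in which a move toward a nonparametric rule is a mistake.

Throughout, $C$ denotes absolute constants, $C_M$ denotes constants depending only on $M$, and

$$r=n+|\mu|^2,\qquad \ell=\log r,\qquad h^2(f,g)=\int(\sqrt f-\sqrt g)^2 .$$

For a set $I$ of coordinates, $f_I$ and $\delta_I^*$ are the analogs of $f$ and $\delta^*$ for $(\mu_i)_{i\in I}$.

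*The baseline.* The following lemma uses the idea of Shao and Strawderman (1994), a sign-changing perturbation near the kink of $\Delta^{JS+}$. We add a tail that keeps the gain polynomial in $r$.

LEMMA 1. *There is an absolute constant $\kappa>0$, and for each $n\ge3$ an explicit function $\hat c=\hat c(|Y|^2)\in[0,1]$, such that $\Delta_0=\hat cY$ satisfies*

$$R(\mu,\Delta_0)\le R(\mu,\Delta^{JS+})-\kappa n/r^2\qquad\text{for all }\mu. \tag{4}$$

*A polynomial correction.* This step is needed only for the sharp bound (3). Let $n_0$ be a large absolute constant. For $n<n_0$ put $\Delta_1=\Delta_0$. For $n\ge n_0$ let

$$\varepsilon=(\log\log n)^{-1/2},\qquad k=\lceil(1+\varepsilon)K\rceil,\qquad\lambda^2=2(1+10\varepsilon)(k+1)\log n .$$

Let $\mathcal P_k$ be the polynomials of degree at most $k$. Let $\hat q\in\mathcal P_k$ minimize $\sum_i\{(q(Y_i)-Y_i)^2+2q'(Y_i)\}$, which is Stein's risk estimate up to a constant, or equivalently the score matching criterion of Hyvärinen (2005). With $\hat u=\hat q(Y)-\Delta_0$, put

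$$\Delta_1=\Delta_0+\Big(1-\frac{\lambda}{|\hat u|}\Big)_+\hat u\,1_{\mathcal A},\qquad \mathcal A=\Big\{\max_i|Y_i|\le4\sqrt{\log n},\ |\hat u|\le n\Big\}. \tag{5}$$

On $\mathcal A$, this is the point nearest to $\Delta_0$ in a confidence ball centered at $\hat q(Y)$.

*The nonparametric rule.* Split the coordinates uniformly at random into two blocks, of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. For a block $I$, use the observations *outside* $I$ to compute two maximum likelihood normal mixtures. The first, $g_1$, has mixing distribution restricted to $[-M_n,M_n]$, and the second, $g_2$, is unrestricted. The slowly increasing sequence $M_n$ is specified after Lemma 3. Let $g=g_1$ if $h^2(g_1,g_2)\le(\log^3n)/n$, and $g=g_2$ otherwise. Put

$$t_I(y)=y+\frac{g'(y)}{g(y)+\rho},\qquad\rho=n^{-9}, \tag{6}$$

and let $T$ be the vector with $T_i=t_I(Y_i)$ for $i\in I$.

*The test.* For $i\in I$ let $d_i=T_i-\hat cY_i$ and $d_i'=t_I'(Y_i)-\hat c$. Let $A$ be a large absolute constant and $s=1/(A\log^3n)$. Define

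$$\begin{aligned}\hat D&=\sum_i\{(T_i-Y_i)^2-(1-\hat c)^2Y_i^2+2d_i'\},\\ \mathrm{pen}&=2s\sum_i(d_i^2+d_i'^2)+\frac As\log(n+|Y|^2).\end{aligned} \tag{7}$$

Here $\hat D$ estimates $L(T)-L(\Delta_0)$. We *accept* $T$ if $\hat D+\mathrm{pen}\le0$. Our estimator is

$$\hat\mu=\begin{cases}T,&\text{if }T\text{ is accepted},\\ \Delta_1,&\text{otherwise.}\end{cases}$$

Averaging $\hat\mu$ over all splits removes the randomization and, by convexity, preserves every risk bound below.

Switching between estimators on the basis of a confidence bound for the difference in loss was proposed by Trippe, Deshpande and Broderick (2023). For confidence balls based on Stein's risk estimate, see Beran and Dümbgen (1998). Lemma 1 is what turns such confidence statements into dominance in risk.

**3. Dominance and optimality in compound decision.** Let $N=N(\mu)$ be the number of intervals $[j,j+1)$, $j\in\mathbb Z$, that contain a coordinate of $\mu$.

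THEOREM 1. *The estimator $\hat\mu$ has the following properties.*

(a) *For every $n\ge3$ and every $\mu\in\mathbb R^n$,*

$$R(\mu,\hat\mu)\le R(\mu,\Delta^{JS+})-\frac{\kappa n}{2(n+|\mu|^2)^2}. \tag{8}$$

(b) *For every $n\ge3$ and every $\mu\in\mathbb R^n$,*

$$R(\mu,\hat\mu)\le R^*(\mu)+C(N+\ell)\ell^5. \tag{9}$$

(c) *For every fixed $M>0$,*

$$\sup_{\|\mu\|_\infty\le M}\{R(\mu,\hat\mu)-R^*(\mu)\}\le(2+o(1))\frac{\log^2n}{\log\log n}. \tag{10}$$

REMARK 1 (*Sparse problems*). By (9), $\limsup R(\mu,\hat\mu)/R^*(\mu)\le1$ whenever $R^*(\mu)/\{(N+\ell)\ell^5\}\to\infty$. This includes the setting of Brown and Greenshtein (2009), where $\|\mu\|_\infty=n^{o(1)}$ and $R^*$ exceeds a power of $n$. It also allows clusters of means at polynomial distances from each other.

REMARK 2 (*Admissibility*). The admissible estimators form a complete class in this problem [Brown (1986), Appendix to Chapter 4]. Hence some admissible estimator satisfies (a)–(c). This argument gives existence only.

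REMARK 3 (*On the constants*). We have not computed $A$ or $n_0$, and the procedure is not tuned for practical use. We do not claim that the power of $\ell$ in (9) is optimal.

The theorem follows from Lemma 1 and five further lemmas. The first two concern the rule (6). Inequality (12) is a variant of an inequality of Jiang and Zhang (2009).

LEMMA 2. *Let $g$ be any normal mixture, define $t$ by (6), and put $d_c(y)=t(y)-cy$ for $c\in[0,1]$. Then $|t(y)-y|\le C\sqrt{\log n}$ and $|t'|\le C\log n$. With $\Theta=C\sqrt{\log n}$, every nonempty $I$ satisfies*

$$\int d_c'^2f_I\le C\log^3n\int\min(d_c^2,\Theta^2)f_I+Cn^{-2}, \tag{11}$$

$$\int(t-\delta_I^*)^2f_I\le C(\log^3n)\,h^2(g,f_I)+Cn^{-2}. \tag{12}$$

Write $\|u\|_I^2=\sum_{i\in I}u(Y_i)^2$, and let $S=\sum_I\|t_I-\delta_I^*\|_I^2$, the sum being over the two blocks.

LEMMA 3. (a) *For any choice of $M_n$, $ES\le C(N+\log n)\log^5n$.*

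(b) *For each $M\ge1$ there are $C_M$ and $n_M$ such that $ES\le C_MK^2$ whenever $M_n=M$, $n\ge n_M$ and $\|\mu\|_\infty\le M$.*

Let $M_n$ be the largest integer $M\le n$ with $n\ge n_M$ and $C_M^2\le\log\log n$, or 1 if there is none. Then $M_n\to\infty$. Consequently $ES=o(K\log n)$ uniformly over $\|\mu\|_\infty\le M$, for every fixed $M$.

In the next lemma, $L_I(u)=\sum_{i\in I}(u(Y_i)-\mu_i)^2$.

LEMMA 4. *Fix $I$ and $x\ge\log n$. Let $\mathcal E_0=\{\max_iZ_i^2\le4x\}$ and $b^2=1+\min(\|\mu\|_\infty^2,Cx)$. Let $d$, $u$ and $\psi$ be fixed functions such that $d$ is $C^1$, $|sd'|\le1/2$ and $0\le\psi\le D$. For each of the following statements, the probability that $\mathcal E_0$ occurs and the statement fails is at most $2e^{-x}$:*

$$\Big|\sum_{i\in I}\{Z_id(Y_i)-d'(Y_i)\}\Big|\le s(\|d\|_I^2+\|d'\|_I^2)+x/s, \tag{13}$$

$$\tfrac12\|u-\delta_I^*\|_I^2-4b^2x\le L_I(u)-L_I(\delta_I^*)\le\tfrac32\|u-\delta_I^*\|_I^2+4b^2x, \tag{14}$$

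$$\frac{|I|}2\int\psi f_I-Dx\le\sum_{i\in I}\psi(Y_i)\le2|I|\int\psi f_I+Dx. \tag{15}$$

The last two lemmas concern the polynomial correction. Let $X=(L(\Delta_1)-L(\Delta_0))_+$.

LEMMA 5. (a) *For all $n\ge3$ and all $\mu$, $EX\le\kappa n/(4r^2)$.*

(b) *For fixed $M$, uniformly over $\|\mu\|_\infty\le M$, we have $L(\Delta_1)\le\min_{p\in\mathcal P_k}L(p(Y))+\Upsilon$, where $\Upsilon\ge0$ and $E\Upsilon\le(2+o(1))K\log n$.*

LEMMA 6. *Fix $M$ and let $n$ be large. Suppose that $\|\mu\|_\infty\le M$ and that $\int(\delta^*(y)-cy)^2f\le n^{-3/4}$ for some $c\in[0,1]$. Then $\int(\delta^*-p)^2f\le1/n$ for some $p\in\mathcal P_k$.*

PROOF OF THEOREM 1. *Step 1: a good event.* Put $x=A_0\ell$, where $A_0$ is a large absolute constant. Condition on the split and, when treating a block $I$, on the observations outside it. Then $t_I$ is a fixed function. Let $\mathcal E$ be the event that $\mathcal E_0$ occurs and that the following hold for all $c\in[0,1]$, with each bound relaxed by 1.

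- For each block: (13) with $d=d_c$; (14) with $u=t_I$, $u=\delta^*$ and $u=cy$; and (15) with $\psi=d_c'^2$ and $\psi=\min(d_c^2,\Theta^2)$.
- For $I=\{1,\dots,n\}$: (14) with $u=cy$ and, if $n\ge n_0$, with $u=p^*$, the $L^2(f)$ projection of $\delta^*$ on $\mathcal P_k$; and (15) with $\psi=\min\{(cy-\delta^*)^2,\log^2n\}$.

The condition $|sd_c'|\le1/2$ holds by Lemma 2 when $A$ is large. On $\mathcal E_0$, all these expressions are Lipschitz in $c$ with constant at most $CA_0r^3$. A union bound over a grid of values of $c$ therefore gives $P(\mathcal E^c)\le CA_0r^{3-A_0}$.

Since $|T_i-Y_i|\le C\sqrt{\log n}$ and $|\Delta_1-\Delta_0|\le n$, we have $EL(\hat\mu)^2\le Cr^4$. By Cauchy–Schwarz and $r\ge3$, we can fix $A_0$ so that

$$E\{L(\hat\mu)1_{\mathcal E^c}\}\le\kappa n/(4r^2). \tag{16}$$

On $\mathcal E_0$ we have $|Z|^2\le4A_0n\ell$. Hence the ratio of $\log(n+|Y|^2)$ to $\ell$ is bounded above and below by positive constants depending only on $A_0$. We take $A$ so large that $A\log(n+|Y|^2)\ge5x$ on $\mathcal E_0$.

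*Step 2: dominance.* Expanding the squares gives

$$L(T)-L(\Delta_0)-\hat D=2\sum_i(Z_id_i-d_i').$$

By (13) with $c=\hat c$, this is at most $\mathrm{pen}$ in absolute value on $\mathcal E$. On $\mathcal E$, therefore, acceptance implies $L(T)\le L(\Delta_0)$, and so $L(\hat\mu)\le L(\Delta_0)+X$ in either case. Now (8) follows from (4), (16) and Lemma 5(a).

*Step 3: the oracle inequality.* We work on $\mathcal E$. Put $L^*=\sum_IL_I(\delta_I^*)$ and $S'=\sum_I\|\hat cy-\delta_I^*\|_I^2$. By (14),

$$\begin{aligned}L(T)&\le L^*+\tfrac32S+Cb^2x,\\ L(\Delta_0)&\ge L^*+\tfrac12S'-Cb^2x,\\ L^*&\le L(\delta^*(Y))+Cb^2x.\end{aligned} \tag{17}$$

By (15), then (11), then (15) again,

$$\sum_i d_i'^2\le C\log^3n\Big(\sum_i d_i^2+x\log n\Big).$$

Also $\sum d_i^2\le2S+2S'$. For $A$ large enough, it follows that $2\,\mathrm{pen}\le(S+S')/8+C\ell^4$.

If $T$ is rejected, Step 2 gives $L(\Delta_0)\le L(T)+2\,\mathrm{pen}$. With (17) and $b^2x\le C\ell^2$, this yields

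$$L(\Delta_0)-L^*\le\tfrac{13}8S+\tfrac14\{L(\Delta_0)-L^*\}+C\ell^4 .$$

Hence, on rejection,

$$L(\Delta_0)\le L(\delta^*(Y))+3S+C\ell^4. \tag{18}$$

In either case $L(\hat\mu)\le L(\delta^*(Y))+3S+C\ell^4+X$. Taking expectations and using (16) and Lemmas 3(a) and 5(a) proves (9).

*Step 4: bounded means.* Let $\|\mu\|_\infty\le M$. Then $b^2x\le C_M\log n$ and $ES=o(K\log n)$.

Suppose first that the hypothesis of Lemma 6 holds. On $\mathcal E$, combining (17), Lemma 5(b) and (14) with $u=p^*$ gives

$$L(\hat\mu)-L(\delta^*(Y))\le\tfrac32S+\Upsilon+\tfrac32\sum_i(p^*-\delta^*)^2(Y_i)+C_M\log n.$$

By Lemma 6, the sum has expectation at most 1. So the regret is at most $(2+o(1))K\log n$.

Otherwise, $n\int(\delta^*-cy)^2f>n^{1/4}$ for every $c\in[0,1]$. Truncating $(\delta^*-cy)^2$ at $\log^2n$ changes this quantity by at most 1 for large $n$, because $|\delta^*-cy|\le M+|y|$. So (14) and (15) give $L(\Delta_0)-L(\delta^*(Y))\ge n^{1/4}/5$ on $\mathcal E$.

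If $T$ is rejected, (18) now forces $S\ge n^{1/4}/20$, and the term $C\ell^4$ in (18) is at most $S$. In either case, on $\mathcal E$,

$$L(\hat\mu)\le L(\delta^*(Y))+4S+C_M\log n+X.$$

The regret is then $o(K\log n)$. This proves (10). □

**4. The price of dominance.** The bound (10) cannot be improved. This remains true if we ask only for dominance over $\Delta^{JS}$ and measure regret in the weaker, empirical Bayes sense.

THEOREM 2. *Fix $M>0$. Uniformly over estimators $\Delta$ with $R(\mu,\Delta)\le R(\mu,\Delta^{JS})$ for all $\mu\in\mathbb R^n$,*

$$\sup_{G:\,G([-M,M])=1}\{E_GR(\mu,\Delta)-nB(G)\}\ge(2-o(1))\frac{\log^2n}{\log\log n}. \tag{19}$$

COROLLARY 1. *For every $M>0$, the minimax regret among estimators dominating $\Delta^{JS}$ is asymptotic to $2\log^2n/\log\log n$. This holds for the compound regret over $[-M,M]^n$ and for the empirical Bayes regret over priors on $[-M,M]$. The same is true with $\Delta^{JS+}$ in place of $\Delta^{JS}$.*

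PROOF. Combine (2), (8), (10) and (19). □

REMARK 4. The two factors in (3) have different sources. Under certain normal priors, an estimator that dominates $\Delta^{JS}$ must stay close to it except with probability $n^{-1+o(1)}$. It therefore cannot react to a departure from normality whose total $\chi^2$ size is below $2\log n$. A bounded prior can place such a departure at Hermite degree almost $K$, where each unit of $\chi^2$ costs about $K$ in risk. Step 4 above shows that this price is paid only where the oracle is nearly linear.

The proof is a constrained risk argument in the spirit of Brown and Low (1996). It uses Gauss quadrature as in Wu and Verdú (2010).

We need some standard facts. Let $He_j(z)=E(z+\mathrm iZ_1)^j$ be the Hermite polynomials. For $\sigma^2=1+\tau$, let $\phi_\sigma$ be the $N(0,\sigma^2)$ density, and let $\|\cdot\|_q$ be the norm of $L^q(\phi_\sigma)$. The functions $H_j(y)=He_j(y/\sigma)/\sqrt{j!}$ are orthonormal, and $H_j'=\sqrt jH_{j-1}/\sigma$. If $v=f_G/\phi_\sigma=\sum_j a_jH_j$, then

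$$a_j=\frac1{\sigma^j\sqrt{j!}}\int E(\theta+\mathrm i\sqrt\tau Z_1)^j\,dG(\theta),\qquad\delta^G(y)=\frac\tau{\sigma^2}y+\frac{v'(y)}{v(y)}. \tag{20}$$

By hypercontractivity, $\|p\|_q\le(q-1)^{j/2}\|p\|_2$ for $q\ge2$ and every polynomial $p$ of degree at most $j$.

PROOF OF THEOREM 2. *Step 1: $\Delta$ is close to $\Delta^{JS}$ under some normal prior.* Let $\tau_0=M^2/(20\log n)$. Consider the prior $\pi$ under which $\mu\sim N(0,\tau I_n)$ given $\tau$, and $\beta=1/(1+\tau)$ has density proportional to $\beta^{-2}\omega(\beta)$. Here $\omega$ is a squared-cosine bump supported on the interval where $\tau_0\le\tau\le2\tau_0$. Then $E(\omega'/\omega)^2\le C/\tau_0^2$.

With $W=|Y|^2$, the posterior density of $\beta$ is proportional to $\beta^{n/2-2}\omega(\beta)e^{-\beta W/2}$. Integration by parts gives

$$E(\beta\mid Y)=\frac{n-2}W+\frac2WE\Big(\frac{\beta\omega'}\omega\,\Big|\,Y\Big).$$

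The Bayes estimator is $\Delta^\pi=(1-E(\beta\mid Y))Y$, and $E(W^{-1}\mid\beta)=\beta/(n-2)$. Hence $E_\pi|\Delta^{JS}-\Delta^\pi|^2\le C/(n\tau_0^2)$.

The Bayes risk of $\Delta$ is at most that of $\Delta^{JS}$, so $E_\pi|\Delta-\Delta^\pi|^2$ obeys the same bound. By the triangle and Markov inequalities, there is a $\tau\in[\tau_0,2\tau_0]$ such that, for $Y\sim N(0,\sigma^2I_n)$,

$$P(|\Delta-\Delta^{JS}|>1)\le C_M(\log^2n)/n. \tag{21}$$

*Step 2: a nearby prior.* Fix $\gamma\in(0,1)$ and put $m=\lfloor(1-\gamma)K/2\rfloor$. Let $Q$ be the $m$-point Gauss quadrature of $N(0,\tau)$. It matches the moments of $N(0,\tau)$ of order less than $2m$. Its atoms are the zeros of $He_m(\cdot/\sqrt\tau)$. They satisfy $\theta^2\le4m\tau$, so they lie in $[-M,M]$ for large $n$.

Let $v_Q=f_Q/\phi_\sigma$. By (20), its coefficients $a_1,\dots,a_{2m-1}$ vanish. Since $He_{2m}-He_m^2$ has degree less than $2m$, we have $\int He_{2m}(\theta/\sqrt\tau)\,dQ=-m!$. Therefore

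$$\|v_Q-1\|_2^2\ge a_{2m}^2=(\tau/\sigma^2)^{2m}\binom{2m}m^{-1}\ge n^{-(1-\gamma)-o(1)}.$$

Moreover,

$$\frac{\phi(y-\theta)}{\phi_\sigma(y)}=\sigma e^{\theta^2/(2\tau)}\exp\Big\{-\frac\tau{2\sigma^2}\Big(y-\frac{\sigma^2\theta}\tau\Big)^2\Big\}.$$

Thus $v_Q$ and $|v_Q'|$ are bounded by $Ce^{2m}=n^{o(1)}$.

Let $G=(1-\alpha)N(0,\tau)+\alpha Q$ and $v=f_G/\phi_\sigma=1+\alpha(v_Q-1)$. Choose $\alpha$ so that $n\|v-1\|_2^2=2(1-\gamma)\log n$. Then $\alpha\le n^{-\gamma/2+o(1)}$, so $v\to1$ and $v'\to0$ uniformly on the line.

*Step 3: the regret at $G$.* Under $G$, the log-likelihood ratio $\sum_i\log v(Y_i)$ has mean $(1-\gamma+o(1))\log n$ and variance $O(\log n)$. With probability tending to one, the likelihood ratio is therefore at most $n^{1-\gamma/2}$. By (21), $P_G(|\Delta-\Delta^{JS}|>1)\to0$.

The first four moments of $f_G$ are those of $\phi_\sigma$. Hence $|\Delta^{JS}-\tau Y/\sigma^2|=O_P(1)$, and so $|\Delta-\tau Y/\sigma^2|=O_P(1)$.

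On the other hand, (20) gives $|\delta^G(Y)-\tau Y/\sigma^2|^2=\sum_i(v'/v)^2(Y_i)$. This is a sum of independent terms in $[0,1]$, with mean

$$\Gamma=(1+o(1))\,n\|v'\|_2^2\ge(1+o(1))\,2m\,n\|v-1\|_2^2=(2(1-\gamma)^2+o(1))K\log n.$$

The sum is thus $(1+o_P(1))\Gamma$. It follows that

$$E_GR(\mu,\Delta)-nB(G)=E_G|\Delta-\delta^G(Y)|^2\ge(1-o(1))\Gamma.$$

Finally, let $G'$ be $G$ conditioned on $[-M,M]$, a set of $G$-probability at least $1-2n^{-5}$. Because $0\le R(\mu,\Delta)\le n$, we have $E_{G'}R(\mu,\Delta)\ge E_GR(\mu,\Delta)-o(1)$. Using $\delta^G$ under $G'$ shows that $nB(G')\le nB(G)+o(1)$. Letting $\gamma\downarrow0$ completes the proof. □

## APPENDIX

PROOF OF LEMMA 1. Put $\nu=n-2$ and $W=|Y|^2$. Let $J$ be Poisson with mean $|\mu|^2/2$, and let $W$ given $J=j$ have the $\chi^2_{n+2j}$ density $p_j$. The representation of James and Stein (1961) reads

$$R(\mu,c(W)Y)=|\mu|^2+E\{c(W)^2W-4Jc(W)\}. \tag{22}$$

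Let $\chi(w)=\{w-\nu-\nu\log(w/\nu)\}/2\ge0$. Put $\psi=\chi1_{\{w>\nu\}}$, $q=e^{\psi-\chi}\le1$ and $P_j=p_j/q$. For a constant $C_j>0$,

$$P_j(w)=C_j(w/\nu)^je^{-\psi(w)},\qquad2wP_j'=\{2j-(w-\nu)_+\}P_j.$$

Consider $c(w)=(1-\nu/w)_++\gamma\beta(w)/(wq(w))$, with $\gamma>0$ and $\beta$ to be chosen. Relative to $\Delta^{JS+}$, the expectation in (22), conditional on $J=j$, changes by

$$-4\gamma\int\beta P_j'+\gamma^2\int\frac{\beta^2}{wq}P_j. \tag{23}$$

Let $w_i=\nu e^{i/\sqrt\nu}$ for $i=-1,0,1,2$. Put $\alpha_i=b_ie^{\psi(w_i)}$, where $(b_{-1},b_0,b_1,b_2)=(-400,440,-41,1)$. With $z=e^{j/\sqrt\nu}\ge1$,

$$\sum_i\alpha_iP_j(w_i)=C_jz^{-1}(z-1)(z-20)^2\ge0.$$

For all $\nu\ge1$ we have $1/4\le\psi(w_1)\le0.36$ and $0\le\psi(w_2)\le2.2$. Hence

$$\vartheta:=-\sum_i\alpha_i=41(e^{\psi(w_1)}-1)-(e^{\psi(w_2)}-1)\in[3,18].$$

Define $\beta(w)=0$ for $w<w_{-1}$, and

$$\beta(w)=\sum_{i:\,w_i>w}\alpha_i+\vartheta w_{-1}/w\qquad\text{for }w\ge w_{-1}.$$

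Let $m(w)=\vartheta w_{-1}w^{-2}1_{\{w\ge w_{-1}\}}$. Integration by parts gives

$$\int\beta P_j'=\sum_i\alpha_iP_j(w_i)+\int mP_j\ge\int mP_j.$$

For $w\ge w_{-1}$ we have $q\ge e^{-1/4}$ and $|\beta|\le Cw_{-1}/w$, so $\beta^2/(wq)\le Cm$. For a small absolute $\gamma$, it follows that (23) is at most $-2\gamma\int mp_j$ for every $j$, and also that $c\le1$. By (22), replacing $c$ by its positive part $\hat c$ can only lower the risk.

The gain over $\Delta^{JS+}$ is therefore at least $2\gamma Em(W)$. Now $P(W\ge\nu)\ge1/2$, $P(W>4r)\le1/4$ and $n/(3e)\le w_{-1}\le\nu$. So the gain is at least $\kappa n/r^2$. □

PROOF OF LEMMA 2. Let $\eta$ be a small absolute multiple of $(\log n)^{-1/2}$. For real $u$ and complex $z$ with $|z|\le8\eta$,

$$|\phi(u+z)-\phi(u)|\le\phi(u)\big(e^{|uz|+|z|^2/2}-1\big).$$

The right side is at most $\phi(u)/2$ if $|u|\le5\sqrt{\log n}$, and at most $\rho/2$ otherwise. Hence every normal mixture $g$ satisfies

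$$|g(y+z)-g(y)|\le\{g(y)+\rho\}/2,\qquad y\in\mathbb R,\ |z|\le8\eta. \tag{24}$$

Thus $F_g=\log(g+\rho)$ is analytic on these discs, and $|F_g(y+z)-F_g(y)|\le\log2$. Since $t(y)=y+F_g'(y)$, Cauchy's estimates give the bounds on $t$ and $t'$. They also give $|F_g'|\le C/\eta$ within distance $4\eta$ of the real line.

We claim the following. Let $F$ be real on the line and analytic within distance $4\eta$ of it. Suppose that $|F(y+z)-F(y)|\le\Theta'$ for real $y$ and $|z|\le4\eta$, where $\Theta'\le C\sqrt{\log n}$. Then

$$\int F'^2f_I\le C\log^3n\int\min(F^2,\Theta'^2)f_I+Cn^{-2}. \tag{25}$$

To prove this, note that $|F'|\le\Theta'/\eta$ on the line. Partition the line into intervals $J=[y_0-\eta,y_0+\eta)$, and let $2J$ denote the concentric interval of twice the length. If $f_I(y_0)<2\rho$, then $f_I\le4\rho$ on $J$ by (24). The total mass of such intervals is at most

$$\int\min(f_I,4\rho)\le2\sqrt\rho\int\sqrt{f_I}\le C\sqrt{\rho n}=Cn^{-4}, \tag{26}$$

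so their contribution to (25) is negligible.

For each remaining interval, (24) shows that $f_I$ is comparable to $f_I(y_0)$ on $2J$. If $|F(y_0)|>2\Theta'$, then $|F|\ge\Theta'$ on $J$, and $F'^2\le\eta^{-2}\min(F^2,\Theta'^2)$ there.

If $|F(y_0)|\le2\Theta'$, then $|F|\le3\Theta'$ on the disc of radius $4\eta$. The Taylor polynomial $p$ of degree $m=\lceil10\log n\rceil$ satisfies $|F-p|\le3\Theta'2^{-m}$ on $2J$ and $|F'-p'|\le C\Theta'2^{-m}/\eta$ on $J$. Expansion in Legendre polynomials gives $\int_{-1}^1(1-u^2)p'^2\le m(m+1)\int_{-1}^1p^2$, and hence $\int_Jp'^2\le C(m/\eta)^2\int_{2J}p^2$. Therefore

$$\int_JF'^2\le C\log^3n\int_{2J}\{\min(F^2,\Theta'^2)+n^{-10}\}.$$

Multiplying by $f_I(y_0)$ and summing over the intervals proves (25).

Taking $F=d_c$ and $\Theta'=\Theta$ gives (11). For (12), take $F=F_g-F_{f_I}$ and $\Theta'=2$, and use

$$\min(F^2,4)f_I\le C\big(\sqrt{g+\rho}-\sqrt{f_I+\rho}\big)^2\le C(\sqrt g-\sqrt{f_I})^2.$$

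It remains to compare $y+F_{f_I}'$ with $\delta_I^*$. Their difference has absolute value $|f_I'/f_I|\,\rho/(f_I+\rho)$. By Jensen's inequality, $\int(f_I'/f_I)^4f_I\le3$. Cauchy–Schwarz and (26) then bound the squared $L^2(f_I)$ norm of the difference by $Cn^{-2}$. □

PROOF OF LEMMA 3. Let $I$ be a block, $J$ its complement and $m=|J|$. The variance formula for sampling without replacement gives

$$Eh^2(f_I,f)\le E\int\frac{(f_I-f)^2}f\le\frac1{|I|}\int\max_i\phi(y-\mu_i)\,dy\le\frac{2N}{|I|}.$$

The same holds for $J$, so $Eh^2(f_I,f_J)\le CN/n$.

We use Theorem 2.1 of Saha and Guntuboyina (2020), in dimension one. Suppose $m\ge2$, and let $\hat g$ be an estimated normal mixture with $\prod_{i\in J}\hat g(Y_i)\ge\prod_{i\in J}f_J(Y_i)$. Then

$$P\{h^2(\hat g,f_J)\ge CuN(\log^2m)/m\}\le2m^{-u},\qquad u\ge1. \tag{27}$$

This applies to $g_2$, and $h^2(g,g_2)\le(\log^3n)/n$ by construction. Hence $Eh^2(g,f_I)\le C(N+\log n)(\log^2n)/n$, a bound that is trivial if $m=1$. Since $ES=\sum_I|I|\,E\int(t_I-\delta_I^*)^2f_I$, part (a) follows from (12).

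For (b) we use two known inequalities for mixing distributions $G,H$ on $[-M,M]$. The first, due to Jia, Polyanskiy and Wu (2023), is

$$\int(f_H-f_G)^2/f_G\le C_Mh^2(f_G,f_H). \tag{28}$$

The second is Theorem 1 of Chen and Wu (2026). For small $h=h(f_G,f_H)$, it bounds $\int(\delta^H-\delta^G)^2f_G$ by $C_Mh^2\log(1/h)/\log\log(1/h)$. The integral is always at most $4M^2$, so for large $n$,

$$\int(\delta^H-\delta^G)^2f_G\le C_M\{Kh^2(f_G,f_H)+1/n\}. \tag{29}$$

Now (27) applies also to $g_1$. It shows that $g=g_1$ except with probability $n^{-3}$, for large $n$. By (12), the exceptional event contributes $o(1)$ to $ES$.

If $g=g_1=f_H$, then $|t_I-\delta^H|\le(|y|+M)\rho/(g+\rho)$, and $g\ge n^{-5}$ for $|y|\le3\sqrt{\log n}$. Hence $\int(t_I-\delta^H)^2f_I\le1/n$. In view of (29), it suffices to prove

$$Eh^2(g_1,f_J)\le C_MK/m. \tag{30}$$

For identically distributed observations this rate is due to Hundrieser and Manole (2026). We give a proof for fixed means.

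Let $\mathcal U$ be the convex set of functions $u=(f_H-f_J)/(2f_J)$ with $H$ supported on $[-M,M]$, and let $\|u\|^2=\int u^2f_J$. Let $u_1\in\mathcal U$ correspond to $g_1$. By concavity, $\sum_{i\in J}\log(1+\vartheta u_1(Y_i))\ge0$ for all $\vartheta\in[0,1]$. Kullback–Leibler divergence dominates $h^2$, so (28) gives

$$\sum_{i\in J}E\log(1+u(Y_i))\le-m\|u\|^2/C_M,\qquad u\in\mathcal U.$$

Thus $\|u_1\|\ge z$ implies $V(z)\ge mz^2/C_M$, where

$$V(z)=\sup_{u\in\mathcal U,\ \|u\|\le z}\Big|\sum_{i\in J}\{\log(1+u(Y_i))-E\log(1+u(Y_i))\}\Big|.$$

Write $f_H/\phi=\int e^{\theta y-\theta^2/2}\,dH$, and expand $e^{\theta y}$ to degree $j=\lceil3K\rceil$. Every $u\in\mathcal U$ is then an element of the $(j+1)$-dimensional space $(\phi/f_J)\mathcal P_j$ plus a remainder bounded by

$$\Phi(y)=\frac{\phi(y)}{f_J(y)}\,e^{M|y|}\,\frac{(M|y|)^{j+1}}{(j+1)!}.$$

Since $\phi/f_J\le e^{M|y|+M^2/2}$, we have $\|\Phi\|^2\le(C_M/j)^j\le n^{-2}$ for large $n$.

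The map $u\mapsto\log(1+u)$ is 2-Lipschitz on $[-1/2,\infty)$. Symmetrization and contraction [Ledoux and Talagrand (1991), Theorem 4.12] therefore give, for $z^2\ge K/m$,

$$EV(z)\le C(z+1/n)\sqrt{m(j+1)}+C\le Cz\sqrt{mK}.$$

The Hoffmann-Jørgensen inequality [ibid., Theorem 6.20] bounds the $L^4$ norm of $V(z)$ by a constant times the sum of its mean and the $L^4$ norm of the largest summand. The latter is at most $C_M\sqrt{\log n}$, because $|\log(1+u(y))|\le C_M(1+|y|)$. Hence $EV(z)^4\le C_M(z^2mK)^2$, and

$$P(\|u_1\|\ge z)\le C_M\{K/(mz^2)\}^2,\qquad z^2\ge K/m.$$

Integrating, and using $h^2(g_1,f_J)\le4\|u_1\|^2$, proves (30). □

PROOF OF LEMMA 4. For (13) we use a one-dimensional case of the Gaussian change of variables of Ramer (1974). The map $y\mapsto y-sd(y)$ is an increasing bijection, so

$$E\big[\exp\{sZ_id(Y_i)-s^2d(Y_i)^2/2\}\,\{1-sd'(Y_i)\}\big]=1.$$

Use $1-w\ge e^{-w-w^2}$ for $|w|\le1/2$, multiply over $i\in I$, and apply Markov's inequality. Repeating the argument with $-d$ gives (13).

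For (14), consider the Bayes model whose prior is the empirical distribution of $(\mu_i)_{i\in I}$. In it, $E(e^{(\theta-y)^2/2}\mid y)=\phi(0)/f_I(y)$. By Jensen's inequality and Hoeffding's lemma, the centered posterior at $y$ is sub-Gaussian with variance proxy

$$\beta(y)^2=\min\big[\|\mu\|_\infty^2,\ C\{1+\log(\phi(0)/f_I(y))\}\big].$$

Put $w=u-\delta_I^*$ and $e_i=\delta_I^*(Y_i)-\mu_i$. For real $\vartheta$, consider the numbers

$$E\exp\{\vartheta w(Y_i)e_i-\vartheta^2\beta(Y_i)^2w(Y_i)^2/2\},\qquad i\in I.$$

Their average is an expectation in the Bayes model, so it is at most 1. By the arithmetic–geometric mean inequality, their product is at most 1 as well.

On $\mathcal E_0$ we have $\beta(Y_i)\le b$, because $f_I(Y_i)\ge\phi(Z_i)/n$. Taking $\vartheta=\pm1/(2b^2)$ gives $|\sum_{i\in I}w(Y_i)e_i|\le\|w\|_I^2/4+2b^2x$ with the stated probability. This is (14).

Finally, (15) follows from Markov's inequality and the bounds $e^w\le1+2w$ and $e^{-w}\le1-w/2$ on $[0,1]$. □

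PROOF OF LEMMA 5. We may assume $n\ge n_0$. Let $\Pi$ be the orthogonal projection on the subspace $\{p(Y):p\in\mathcal P_k\}$, which contains $\Delta_0$ and $\Delta_1$. The normal equations for $\hat q$ give

$$\langle\hat q(Y)-\mu,p(Y)\rangle=\xi(p):=\sum_i\{Z_ip(Y_i)-p'(Y_i)\},\qquad p\in\mathcal P_k.$$

Hence $\Xi:=|\hat q(Y)-\Pi\mu|=\sup_p\xi(p)/|p(Y)|$. If $u=\Delta_1-\Delta_0\ne0$, then $\langle u,\hat u\rangle=|u|(|u|+\lambda)$, and so

$$L(\Delta_1)-L(\Delta_0)\le-|u|^2+2|u|(\Xi-\lambda)\le(\Xi-\lambda)_+^2. \tag{31}$$

We also have the crude bound $X\le Cr^21_{\mathcal A}$.

If $\|\mu\|_\infty>10\sqrt{\log n}$, then $P(\mathcal A)\le\exp(-0.18\|\mu\|_\infty^2)$ and $r\le2n\|\mu\|_\infty^2$. The crude bound then gives (a) for large $n_0$.

Assume from now on that $\|\mu\|_\infty\le10\sqrt{\log n}$. All estimates below are uniform in such $\mu$. Let $\|p\|^2=\int p^2f$ and $\mathcal B=\{\max_i|Y_i|\le4\sqrt{\log n}\}$. On $\mathcal B$, every $|Z_i|$ is at most $z_0=14\sqrt{\log n}$.

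Expand $p(\mu_i+\cdot)$ in Hermite polynomials. The map $p\mapsto Z_ip-p'$ raises the Hermite degree by one, so

$$E\{Z_ip(Y_i)-p'(Y_i)\}^2\le(k+1)Ep(Y_i)^2. \tag{32}$$

Moreover $|He_j(z)|/\sqrt{j!}\le\{\sqrt e(1+|z|/\sqrt j)\}^j$, which is $n^{o(1)}$ for $j\le k$ and $|z|\le34\sqrt{\log n}$. Expanding about the $\mu_i$ that minimizes $Ep(Y_i)^2$ gives

$$\sup_{|y|\le24\sqrt{\log n}}\{|p(y)|+|p'(y)|\}\le n^{o(1)}\|p\|. \tag{33}$$

Let $\|p\|=1$, and multiply the $i$th term of $\xi(p)$ by $1_{\{|Z_i|\le z_0\}}$. This changes nothing on $\mathcal B$. By (33), the truncated terms are bounded by $n^{o(1)}$. By integration by parts, their means are at most $n^{-90}$ in absolute value. By (32), their variances sum to at most $n(k+1)$. Bernstein's inequality gives

$$P(\xi(p)\ge z\sqrt n,\ \mathcal B)\le\exp\Big\{-\frac{(1-\varepsilon)z^2}{2(k+1)}\Big\},\qquad1\le z\le\log^2n.$$

Next, hypercontractivity gives $E\,p(Y_i)^21_{\{|Z_i|>z_0\}}\le3^kn^{-40}Ep(Y_i)^2$. Apply Hoeffding's inequality and (33) to each entry of the truncated empirical Gram matrix of an orthonormal basis of $\mathcal P_k$. Except with probability $e^{-n^{1/4}}$, we obtain $|p(Y)|\ge(1-\varepsilon)\sqrt n\|p\|$ for all $p\in\mathcal P_k$.

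The unit sphere of $\mathcal P_k$ has an $\varepsilon$-net of size at most $(3/\varepsilon)^{k+1}=n^{o(\varepsilon)}$. Therefore, for $2\le z\le\log^2n$,

$$P(\Xi>z,\ \mathcal B)\le n^{o(\varepsilon)}\exp\Big\{-\frac{(1-\varepsilon)^5z^2}{2(k+1)}\Big\}+e^{-n^{1/4}}. \tag{34}$$

For large $n$, the right side is at most $n^{-\varepsilon/2}$ at $z=\sqrt\varepsilon\lambda$, at most $n^{-1-\varepsilon}$ at $z=\lambda$, and at most $n^{-20}$ at $z=\log^2n$. By (31) and the crude bound,

$$EX\le n^{-1-\varepsilon}\log^4n+Cr^2n^{-20}.$$

Since $r\le101n\log n$ and $n^\varepsilon$ exceeds every power of $\log n$, this proves (a) for large $n_0$.

For (b), let $\|\mu\|_\infty\le M$ and $\mathcal B'=\mathcal B\cap\{\Xi\le\log^2n\}$. For large $n$ we have $P(\mathcal B')\ge1-n^{-6}$. Also $\mathcal B'\subset\mathcal A$, because $|\hat u|\le\Xi+|\mu|+|Y|$. On $\mathcal A$ we have $|\Delta_1-\hat q(Y)|\le\lambda$, so

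$$L(\Delta_1)=|\Delta_1-\Pi\mu|^2+|\Pi\mu-\mu|^2\le(\lambda+\Xi)^2+\min_{p\in\mathcal P_k}L(p(Y)).$$

Take $\Upsilon=(\lambda+\Xi)^2$ on $\mathcal B'$, and $\Upsilon=L(\Delta_1)$ elsewhere. By (34) and $EL(\Delta_1)^2\le C_Mn^4$,

$$E\Upsilon\le(1+\sqrt\varepsilon)^2\lambda^2+o(1)=(2+o(1))K\log n.\qquad□$$

PROOF OF LEMMA 6. Let $G$ be the empirical distribution of the means. Since $|\delta^*|\le M$, the hypothesis forces $c=o(1)$, uniformly in $\mu$. Put $\tau=c/(1-c)$, $\sigma^2=1+\tau$ and $v=f/\phi_\sigma=\sum_j a_jH_j$. By (20), $\delta^*-cy=v'/v$. Since

$$v(y)=\sigma e^{-cy^2/2}\int e^{\theta y-\theta^2/2}\,dG(\theta),$$

both $\|v\|_2$ and $\|1/v\|_2$ are at most $C_M$.

For $j\ge1$, Cauchy–Schwarz and hypercontractivity give

$$\frac{\sqrt j\,|a_j|}\sigma=\Big|\int\frac{v'}vH_{j-1}f\Big|\le n^{-3/8}\|v\|_2^{1/2}\|H_{j-1}\|_4\le C_M3^{j/2}n^{-3/8}.$$

Thus $|a_j|\le n^{-3/8+o(1)}$ for $1\le j\le k$.

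We next bound $\tau$. Let $m=2\lfloor K/4\rfloor$. By (20) and the binomial theorem,

$$\int\theta^m\,dG=\sum_{j=0}^m\binom mj\sigma^j\sqrt{j!}\,a_j\,E(\sqrt\tau Z_1)^{m-j}.$$

The terms with $j\ge1$ total at most $(Cm)^{m/2}n^{-3/8+o(1)}\le1$ in absolute value. The term with $j=0$ is at least $(\tau m/e)^{m/2}$, and the left side is at most $M^m$. Hence $\tau\le C_M/K$.

For $j>k$, (20) now gives

$$|a_j|\le(M+\sqrt{\tau j})^j/\sqrt{j!}\le(C_M/K)^{j/2}.$$

By the choice of $k$, it follows that $\sum_{j>k}\sqrt j\,7^{j/2}|a_j|\le n^{-1/2-\varepsilon/4}$ for large $n$.

Let $p_0=\sum_{j\le k}a_jH_j'$. By hypercontractivity,

$$\|v'-p_0\|_4\le n^{-1/2-\varepsilon/4},\qquad\|p_0\|_8+\|v-1\|_8\le n^{-3/8+o(1)}.$$

Therefore, for large $n$,

$$\int\Big(\frac{v'}v-p_0\Big)^2f\le\|1/v\|_2\,\big\|(v'-p_0)-p_0(v-1)\big\|_4^2\le\frac1n.$$

The polynomial $p(y)=cy+p_0(y)$ has the required property. □
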